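# Power-law decay and positive conformal anomaly in the two-dimensional random-bond Ising ferromagnet at any strength of disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The square-lattice Ising ferromagnet with two equally likely bond strengths is treated rigorously, for every ratio of the two strengths. The self-dual temperature is shown to be the transition point. At that temperature the averaged spin correlation lies between two negative powers of the distance. On strips of width $L$, the average correlation length lies between two multiples of $L$, and the typical one is strictly shorter. The finite-width conformal anomaly is bounded away from zero. The constants in these bounds do not depend on the amount of disorder. The proofs rest on a new correlation inequality for planar Ising ferromagnets.

---

For a conformally invariant system on a strip, the correlation length determines the exponent $\eta$, and the free energy determines the conformal anomaly $c$ [1]. De Queiroz [2] applied these relations to the random-bond Ising ferromagnet, at bond ratios $r=0.5$ and $0.01$ and widths up to 13. His data were consistent with $\eta=1/4$ for averaged correlations and with $c=1/2$, while typical correlations decayed faster. Weak-disorder field theory [3] and later strip calculations [4] support this picture.

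Much less has been proved. For arbitrary disorder, Chayes and Shtengel [5] showed that the magnetisation vanishes at the self-dual point and that the averaged correlation is at least of order $R^{-2}$. They obtained no power-law upper bound, and could not exclude a critical phase around that point. Crossing estimates are known when the disorder vanishes with the size of the system [6]. Recent preprints [7] treat fixed but *sufficiently weak* disorder. In that regime they locate the transition, prove an annulus-crossing estimate and conformal invariance of interfaces, and conditionally derive the logarithmic growth of the relative second moment of the correlation.

Here we assume no smallness of the disorder, and use none of Refs. [6,7]. The bonds are independent, equal to $J_0$ or $rJ_0$ with probability $1/2$ each, where $0<r\le1$. We write $K_e=J_e/k_BT$, with values $K_+\ge K_-$. The self-dual temperature $T_{sd}$ is given by [8]

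$$\sinh 2K_+\,\sinh 2K_-=1. \tag{1}$$

An overbar denotes the average over bonds. On a strip of width $L$, periodic across, let $\Lambda^0_L$ and $\Lambda^1_L$ be the largest Lyapunov exponents in the sectors even and odd under spin reversal. Let $f_L=-\Lambda_L^0/L$, and let $1/\xi_L^{ave}$ be the exponential decay rate of $\overline{\langle\sigma_0\sigma_R\rangle}$ along the strip. The quantities studied in Ref. [2] are

$$\eta_L^{ave}=\frac{L}{\pi\xi_L^{ave}},\qquad \eta_L^{typ}=\frac L\pi(\Lambda_L^0-\Lambda_L^1),\qquad c_L=\frac{6L^2}{\pi}(f_\infty-f_L).$$

**Theorem.** *There are constants $a_1,a_2,b>0$, independent of $r$, such that at $T=T_{sd}$:*

*(i) in the plane, for all sites $z$ with $R=\|z\|_\infty\ge1$,*

$$a_1R^{-1}\le\overline{\langle\sigma_0\sigma_z\rangle}\le a_2R^{-b};$$

*(ii) for all $L\ge2$, $\ a_1\le\eta^{ave}_L\le a_2$, and $\eta_L^{typ}>\eta_L^{ave}$ if $r<1$;*

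*(iii) for all $L\ge2$, $\ c_L\ge a_1$.*

*(iv) Moreover, averaged correlations decay exponentially for every $T>T_{sd}$, and the averaged spontaneous magnetisation is positive for every $T<T_{sd}$.*

We first derive an inequality valid for each sample. We then use it to show that circuits occur at all scales, and deduce (i)–(iv). Unless stated otherwise, $T=T_{sd}$. The letters $a,a'$ denote positive constants that may change from line to line.

---

We use the random-cluster measure, $\phi(\omega)\propto2^{\#\text{clusters}}\prod_{e\text{ open}}(e^{2K_e}-1)$. To *wire* a set of vertices means to identify them. The following facts are standard [9].

Increasing events are positively correlated (FKG). Their probabilities grow with the couplings, the graph and the wiring. Given the bonds outside a subgraph, the measure inside is the random-cluster measure with the induced wiring. In particular, a bond is open with conditional probability between $\tanh K_e$ and $1-e^{-2K_e}$. The dual configuration has couplings $K_e^*$, with $\tanh K_e^*=e^{-2K_e}$, and by Eq. (1) these have the same law as the $K_e$. Increasing functions of independent couplings are positively correlated (Harris), so $\overline\phi$ also satisfies FKG [5].

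For vertex sets $A,C$ of a graph $G$, wire each set separately and put

$$u_G(A,C)=\langle\sigma_A\sigma_C\rangle=\phi(A\leftrightarrow C),\qquad U_G(A,C)=\overline{u_G(A,C)}.$$

By Griffiths' inequalities, $u$ increases with the couplings and with $G$, $A$ and $C$. It also satisfies

$$u(A,C\cup C')\le u(A,C)+u(A,C'), \tag{2}$$

$$u(A,S)\ge u(A,C)\quad\text{if every path from }A\text{ to }C\text{ meets }S. \tag{3}$$

Indeed, $u(A,C)$ is the magnetisation of $A$ in an infinite field on $C$. Its second derivatives with respect to non-negative fields are non-positive [10], which gives Eq. (2). For Eq. (3), the Markov property gives $u(A,S)=u(A,S\cup C)$.

Consider the rectangle $[0,n+1]\times[0,n]$ with its left and right sides wired. Duality gives $u=(1-u^*)/(1+u^*)$, where $u^*$ has the same law as $u$. This function is convex, so $\overline u\ge\sqrt2-1$. By Eq. (3), opposite sides of any square therefore satisfy

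$$U\ge u_0:=\sqrt2-1. \tag{4}$$

The case $n=0$ gives $\overline{\tanh K}=\overline{e^{-2K}}\ge u_0$.

---

Two crossings that intersect can be joined by FKG, but all four of their ends then remain wired. The next inequality removes the two unwanted wirings at no cost.

**Lemma 1.** *Let $G$ be a planar graph with arbitrary ferromagnetic couplings. Let $A,B,C,D$ be sets of vertices occurring in this cyclic order on its outer face; neighbouring sets may share an end vertex. Then*

$$u(A,B)\ge u(A,C)\,u(B,D). \tag{5}$$

*On the left-hand side, $C$ and $D$ are not wired.*

*Proof.* A shared vertex can be split in two by a bond whose coupling tends to infinity, so we may take the sets disjoint. Wiring $A$ and $B$ from the outset can only increase the right-hand side. Thus let $A=\{v\}$, $B=\{v'\}$, $C=\{1,\dots,t\}$ and $D=\{t+1,\dots,k\}$, in cyclic order. Put $M_{xy}=\langle\sigma_x\sigma_y\rangle$.

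Correlations of cyclically ordered boundary spins are the Pfaffians of their two-point functions [11]. Expansion along the first row gives, for any multilinear $F(\sigma_1,\dots,\sigma_k)$,

$$\langle\sigma_xF\rangle=\sum_jM_{xj}\langle\delta_jF\rangle. \tag{6}$$

Here $\delta_j$ differentiates in $\sigma_j$ and reverses the spins met before $j$ when going round from $x$. The vertex $x$ may be one of $1,\dots,k$, in which case it is counted first and $M_{xx}=1$. Define

$$F_i=\prod_{j\le i}(1-\sigma_j)\prod_{j>i}(1+\sigma_j),\qquad w_i=\frac{\langle F_i\rangle}{\langle F_0\rangle},\qquad \mu_j=\frac{w_{j-1}+w_j}2 .$$

Then $w_i\ge0$ and $w_0=w_k=1$. For $x=v,v'$ we have $\delta_jF_0=(F_{j-1}+F_j)/2$, so

$$u(x,C\cup D)=\sum_j\mu_jM_{xj}. \tag{7}$$

Now take $x=i$ and $F=F_{i-1}$. For $j\ge i$, $\delta_jF$ is again $(F_{j-1}+F_j)/2$. For $j<i$, it is minus the image of that function under global reversal. Since $\sigma_iF_{i-1}=F_{i-1}$, Eq. (6) becomes

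$$\sum_{j>i}\mu_jM_{ij}-\sum_{j<i}\mu_jM_{ij}=\tfrac12(w_{i-1}-w_i).$$

Multiply by $\mu_i$ and sum over $i\le t$. The terms with $j\le t$ cancel in pairs, leaving

$$\sum_{i\in C,\,j\in D}\mu_i\mu_jM_{ij}=\tfrac14(1-w_t^2). \tag{8}$$

Next apply Eq. (7) to the graph with $C$ wired, whose correlations we call $M'$. The left-hand side is unchanged, and so is $\mu_j$ for $j\in D$. The wired vertex has weight $(1+w_t)/2$. Comparing the two identities and using $M'\ge M$, we find

$$\sum_{i\in C}\mu_iM_{vi}=\frac{1+w_t}2\,u(v,C)+\sum_{j\in D}\mu_j(M'_{vj}-M_{vj})\ge\tfrac12u(v,C).$$

In the same way, $\sum_{j\in D}\mu_jM_{v'j}\ge\frac12u(v',D)$.

Finally, for $i\in C$ and $j\in D$, the Pfaffian formula and Griffiths' inequality give

$$M_{vv'}M_{ij}-M_{vi}M_{v'j}=\langle\sigma_v\sigma_{v'}\sigma_i\sigma_j\rangle-M_{vj}M_{v'i}\ge0 .$$

Summing against $\mu_i\mu_j$ and using Eq. (8) yields $\frac14M_{vv'}\ge\frac14u(v,C)\,u(v',D)$. ∎

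The four-point inequality in the last step is a case of the total positivity studied by Lis [12]. By Harris' inequality, Eq. (5) also holds for $U$. By relabelling, it joins either end of one crossing to either end of the other.

---

We now pass from squares to long rectangles. The reflection device is Russo's [13], and the classification of paths follows the treatment of pure random-cluster models in Ref. [14]. The additional difficulty is that conditioning on a path biases the couplings.

**Lemma 2.** *There is an absolute $u_1>0$ such that $U\ge u_1$ between the short sides of every $4n\times n$ rectangle.*

*Proof.* For $n<44$, a single row gives $U\ge u_0^{4n}$. Otherwise put $m=\lfloor n/44\rfloor$, $l=22m$ and $h=2l$, so that $n/2\le h\le n$. We work in the strip $\mathbb Z\times[0,h]$, taken as the increasing limit of rectangles. A *cell* of index $j$ is a segment $[jm,(j+1)m]$ of its bottom or top side.

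It suffices to find two cells whose indices differ by some $d\ge2$ and which have $U\ge a$. If they lie on opposite sides, apply Lemma 1 to this pair and its reflection in $y=l$. In either case we obtain bottom cells with $U(I_0,I_d)\ge a^2$. For $k\ge2$, Lemma 1 gives

$$U(I_0,I_{k-1+d})\ge U(I_0,I_k)\,U(I_{k-1},I_{k-1+d}).$$

After a bounded number of steps the two cells are at least $8h$ apart, and Eq. (3) proves the lemma.

By Eqs. (2) and (4), some bottom cell and some top cell of the square $[0,h]^2$ have $U\ge\varepsilon:=u_0/44^2$ in that square. We may assume that their indices differ by at most one.

Let $W^-=[-3m,-m]$ and $W^+=[m,3m]$. Let $\phi$ be the measure on $G=[-2h,2h]\times[0,h]$ with $A=W^-\times\{0,h\}$ and $B=W^+\times\{0,h\}$ each wired. A *chord* of $W^\pm$ is an open lattice path from $W^\pm\times\{0\}$ to $W^\pm\times\{h\}$. By translation and FKG, chords of both kinds exist with $\overline\phi$-probability at least $\varepsilon^2$.

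Let $E$ be the event that an open path inside $[-l,14m]\times[0,l]$ joins $W^-\times\{0\}$ to the line $x=-l$. Let $E'$ be its mirror image in $x=0$.

*First suppose that $\overline\phi(E)\ge\varepsilon^2/4$.* Translate $E$ by $4m$ and $E'$ by $-4m$. Both paths then lie in $[-18m,18m]\times[0,l]$. One runs from $W^+$ to the left side and the other from $W^-$ to the right side, so they intersect. The translated wirings lie in $\tilde B=[m,7m]\times\{0,h\}$ and in its mirror image $\tilde A$, respectively. By FKG, $U(\tilde A,\tilde B)\ge\varepsilon^4/16$ in the strip.

*Now suppose that $\overline\phi(E)<\varepsilon^2/4$.* Let $g_1$ be the leftmost chord of $W^-$, and $g_2$ the rightmost chord of $W^+$. Let $\gamma_1$ be the part of $g_1$ from the bottom until it first hits one of the lines $x=-l$, $x=14m$, $y=l$. Define $\gamma_2$ from $g_2$ with the mirror-image lines. Call the pair *admissible* if $\gamma_1$ does not end on $x=-l$ and $\gamma_2$ does not end on $x=l$. Admissible pairs have total $\overline\phi$-probability at least $\varepsilon^2/2$.

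Fix an admissible pair of paths, and let $H$ be the event that these are the extremal chords. Put $S_1=g_1\cup A$ and $S_2=g_2\cup B$. If these sets meet, $H$ implies $A\leftrightarrow B$. Otherwise, let $\mathcal D$ be the set of bonds strictly between $g_1$ and $g_2$. The event $H$ does not involve these bonds, and

$$\phi(A\leftrightarrow B\mid H)=u:=u_G(S_1,S_2),$$

which depends only on the couplings in $\mathcal D$. We claim that $\overline u\ge u_0^2/4$. There are two cases.

(a) The path $\gamma_1$ ends on $x=14m$, or symmetrically $\gamma_2$ ends on $x=-14m$. Let $I=[3m,25m]\times\{0\}$. The union of $\gamma_1$ and its reflection in $x=14m$ separates $I$ from the top of the square built on $I$. Apply Eqs. (2)–(4) in the symmetric rectangle $[-l,50m]\times[0,l]$ to obtain $U(\gamma_1,I)\ge u_0/2$. Since $g_2$ separates $g_1$ from $I$, Eq. (3) gives $\overline u\ge u_0/2$.

(b) Both paths end on $y=l$. Each $\gamma_i$, together with its reflection in $y=l$, separates the left side $D$ of the square $[-l,l]\times[0,h]$ from its right side $C$. As before, $U(\gamma_1,C)\ge u_0/2$ and $U(\gamma_2,D)\ge u_0/2$ in this square. Contract each $\gamma_i$ to its starting point, which preserves planarity. Lemma 1 then gives $\overline u\ge U(\gamma_1,\gamma_2)\ge u_0^2/4$.

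It remains to control the bias. Put $\Psi=\phi(H)(1+u)/2$, and note that $(1+u)/2$ is the probability that $\sigma_{S_1}=\sigma_{S_2}$. Up to a factor independent of the couplings in $\mathcal D$, we therefore have $\Psi=Z'/Z$. Here $Z$ is the partition function of $\phi$, and $Z'$ is that of $G$ with all of $S_1\cup S_2$ wired together.

For $e=xy\in\mathcal D$, Griffiths' inequality gives

$$\frac{\partial\ln\Psi}{\partial K_e}=\langle\sigma_x\sigma_y\rangle'-\langle\sigma_x\sigma_y\rangle\ge0 .$$

Harris' inequality in the couplings of $\mathcal D$ now yields

$$\overline{\phi(H)\,u}\ \ge\ \overline{\Psi u}\ \ge\ \overline\Psi\,\overline u\ \ge\ \tfrac18u_0^2\,\overline\phi(H).$$

Summing over admissible pairs gives $U(A,B)\ge u_0^2\varepsilon^2/16$.

Whatever the value of $\overline\phi(E)$, we have shown that $U(\tilde A,\tilde B)\ge a$. Each of these sets consists of twelve cells, so Eq. (2) provides the required pair. ∎

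---

To close a circuit, and so remove the last two wirings, we use the transfer matrix. Consider a square annulus or a finite cylinder of the lattice, with free rims. It consists of concentric rings joined by rungs. Let $\mathcal T$ be the transfer matrix that goes once around. Up to a constant, $\mathcal T$ is a product of factors $e^{K\sigma^z_i\sigma^z_{i+1}}$ for rungs and $e^{K^*\sigma_i^x}$ for bonds of ring $i$.

Introduce Majorana operators by $\sigma_i^x=\mathrm i\psi_{2i-1}\psi_{2i}$ and $\sigma^z_i\sigma^z_{i+1}=\mathrm i\psi_{2i}\psi_{2i+1}$. In the basis $(-\mathrm i)^j\psi_j$, conjugation by one factor acts on two adjacent indices through

$$\begin{pmatrix}\cosh2K&\sinh2K\\ \sinh2K&\cosh2K\end{pmatrix},$$

or through the same matrix with $K^*$. All minors of these matrices, and hence of their product, are non-negative. An invertible matrix with this property has real positive eigenvalues [15]. The product also preserves a quadratic form, so its eigenvalues come in pairs $q_j^{\pm1}$.

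By the spin representation [16], the spectrum of $\mathcal T$ is then

$$\lambda\prod_jq_j^{\,n_j},\qquad n_j\in\{0,1\},\qquad 1>q_1\ge q_2\ge\dots>0, \tag{9}$$

with spin-reversal parity $(-1)^{\sum n_j}$. Here we used the Perron–Frobenius theorem, by which the top eigenvalue $\lambda$ is positive, simple and even.

The ratio of antiperiodic to periodic partition functions is the probability that no cluster winds around. The probability $\chi$ of an open winding circuit, with free rims, therefore satisfies

$$\chi=1-\prod_j\frac{1-q_j}{1+q_j}\ge q_1 .$$

Now take the annulus $\mathcal A_n=\{n\le\|z\|_\infty\le2n\}$. It is covered by four $4n\times n$ rectangles, whose end-to-end correlations we call $u^{(1)},\dots,u^{(4)}$. Unroll the annulus into an infinite periodic planar strip. The ends of successive rectangles interlace along its outer rim.

Repeated use of Lemma 1 shows that the correlation across $k$ periods is at least $(u^{(1)}u^{(2)}u^{(3)}u^{(4)})^k$. By Eqs. (3) and (9), it is at most $q_1^{\,k+o(k)}$. Hence $q_1\ge u^{(1)}u^{(2)}u^{(3)}u^{(4)}$. Lemma 2 and Harris' inequality give our main estimate:

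$$\overline{\chi(\mathcal A_n)}\ge\kappa:=u_1^4\qquad\text{for all }n\ge1\text{ and all }r. \tag{10}$$

Whatever the configuration outside the annulus, a circuit has conditional probability at least $\chi$, and $\chi$ depends only on the couplings in the annulus. The same holds for dual circuits in the dual annulus $\mathcal A_n^*=\mathcal A_n+(\frac12,\frac12)$. For the pure model, Eq. (10) is due to Duminil-Copin, Hongler and Nolin [17].

---

We now prove (i). Let $\mathcal B_n=[-n,n]^2$ and $\alpha(n)=U(0,\partial\mathcal B_n)$. A dual circuit in any of the disjoint annuli $\mathcal A^*_{3^k}$ with $3^{k+1}\le n$ separates $0$ from $\partial\mathcal B_n$. By independence of their couplings,

$$\alpha(n)\le(1-\kappa)^{\lfloor\log_3n\rfloor}\le a'n^{-b}. \tag{11}$$

This gives uniqueness of the Gibbs state and the upper bound in (i).

With averaged probability at least $\kappa^2$, there is an open circuit in $\mathcal A_{4n}$ and a dual circuit in $\mathcal A^*_{9n}$. Take the rightmost point $(x,0)$ of the horizontal axis in the cluster of the open circuit. Then $4n\le x\le18n$. This point has an open arm of radius $n$, and $(x+\frac12,\frac12)$ has a dual arm of radius $n$. These two events are negatively correlated under $\overline\phi$, so

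$$(14n+1)\,\alpha(n)^2\ge\kappa^2 .$$

For $\|z\|_\infty=R$, condition on the outermost open circuit in $\mathcal A_{2R}$. By FKG and Eq. (3),

$$\langle\sigma_0\sigma_z\rangle\ge\chi(\mathcal A_{2R})\,u(0,\partial\mathcal B_{4R})\,u(z,\partial\mathcal B_{4R}).$$

The average of the right-hand side is at least $\kappa\,\alpha(5R)^2\ge\kappa^3/(71R)$. This completes (i).

---

For (ii), let $u_R$ be the correlation between columns $0$ and $R$ of the strip, each wired. Forcing open the bonds within these two columns shows that

$$(\tanh K_-)^{2L}u_R\le\langle\sigma_0\sigma_R\rangle\le u_R .$$

The averaged correlation is supermultiplicative, by the Griffiths and Harris inequalities, so $\xi_L^{ave}$ exists.

Let $Z(s,s')$ be the partition function with spins $s,s'$ on the two columns. Its random-cluster expansion gives $Z(s,s')\le Z(+,+)$ and $|Z(s,s')-Z(s,-s')|\le Z(+,+)-Z(+,-)$. These entries thus control the norms of the transfer-matrix product in the two sectors, and

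$$\frac1{\xi_L^{ave}}=-\lim_{R\to\infty}\frac{\ln\overline{u_R}}R,\qquad \Lambda_L^0-\Lambda_L^1=-\lim_{R\to\infty}\frac{\overline{\ln u_R}}R. \tag{12}$$

Let $L\ge10$ and $n=\lfloor L/5\rfloor$, so that $\mathcal A_n$ fits in the strip. Circuits in two copies of $\mathcal A_n$, displaced along an axis by $n$ or $n+1$, must intersect: their interiors overlap, and neither can enclose the other. A chain of open circuits along the strip gives a lower bound on $\overline{u_R}$. A chain of five dual circuits goes around the strip and blocks it within a slab of length $L$. Therefore

$$\kappa^{R/n+2}\le\overline{u_R}\le(1-\kappa^5)^{\lfloor R/L\rfloor}.$$

For $L<10$ we use instead $u_0^R\le\overline{u_R}\le(1-u_0^L)^R$. This proves the bounds on $\eta_L^{ave}$.

To separate the two rates in Eq. (12), call the $L$ bonds between consecutive columns a *layer*. Suppose all the bonds of some layer have coupling $K$, and let $\mathcal N$ count the open ones. Connection between the end columns implies $\mathcal N\ge1$, and $\max(\mathcal N-1,0)$ is increasing. By FKG,

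$$\partial_K\ln u_R\ge2\,[\phi(\mathcal N\mid\text{connection})-\phi(\mathcal N)]\ge2\phi(\mathcal N=0)\ge2e^{-2KL}.$$

Changing an all-weak layer into an all-strong one thus raises $\ln u_R$ by at least $\Delta=2(K_+-K_-)e^{-2K_+L}$.

Condition on which layers are uniform and on all remaining couplings. The uniform layers are described by independent fair bits $t_j$, and $\ln u_R-\Delta\sum t_j$ increases with each bit. Their mean number is $2^{1-L}R$. The Harris and Jensen inequalities give

$$\ln\overline{u_R}\ge\overline{\ln u_R}+2^{1-L}R\,\ln\cosh(\Delta/2).$$

For $r<1$ we have $\Delta>0$, which completes (ii).

---

We turn to the conformal anomaly. Take a cylinder of circumference $L$ with $N$ columns, and let $\mathcal T$ go around it. Then $\mathrm{Tr}\,\mathcal T^2$ describes a cylinder of circumference $2L$ in which each coupling occurs twice. By Griffiths' inequality, $\partial^2\ln Z/\partial K_e\partial K_{e'}\ge0$. Making the two copies of a coupling independent, one pair at a time, can therefore only lower $\overline{\ln Z}$. Hence

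$$f_{2L}-f_L\ge\limsup_{N\to\infty}\frac{-\overline{\ln\theta}}{2LN},\qquad \theta=\frac{\mathrm{Tr}\,\mathcal T^2}{(\mathrm{Tr}\,\mathcal T)^2}. \tag{13}$$

By Eq. (9), $\theta\le1$, so $f_L\le f_{2L}\le\dots\le f_\infty$. We show that $\theta$ is exponentially small in $N/L$, using the disagreement set of two Ising copies and its known FKG property [18].

Let $S$ be the set where two independent spin configurations differ. Its weight is $Y(S)Y(S^c)$, where $Y(S)$ is the partition function on $S$ with doubled couplings. Exchanging the copies across a seam reverses the seam couplings inside $S$. Thus $\theta$ is the expectation of $\rho(S)$, the probability that the free random-cluster model on $S$, with doubled couplings, has no winding cluster. The function $\rho$ is decreasing, and $\rho(S)\le\prod_j\rho(S\cap V_j)$ for disjoint blocks $V_j$ of consecutive columns.

Adding a vertex $x$ to $S$ multiplies $Y$ by $2\langle\cosh(2\sum_{y\in S}K_{xy}\sigma_y)\rangle_S$. By Griffiths' inequalities this factor grows with the surrounding graph, and is largest for plus boundary conditions. Two facts follow:

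- The weight $Y(S)\,Y^+(V_j\setminus S)$, which describes two copies on $V_j$ with plus ends, satisfies the FKG lattice condition.
- Given $S$ outside $V_j$, the law of $S\cap V_j$ has an increasing density with respect to this weight.

The conditional expectation of $\rho(S\cap V_j)$ is therefore at most its value with plus ends. Consequently

$$\theta\le\prod_j\theta_j,\qquad\theta_j=\frac{\mathrm{Tr}\,\mathcal T_j^2}{(\mathrm{Tr}\,\mathcal T_j)^2}, \tag{14}$$

where $\mathcal T_j$ goes around $V_j$ with plus ends.

The matrix $\mathcal T_j$ is a diagonal block of a free-rim transfer matrix, in the limit of infinite couplings along the rims. By Eq. (9), its eigenvalues $\lambda_1>\lambda_2\ge\dots$ are non-negative. Thus $\theta_j\le1/(1+\lambda_2/\lambda_1)$.

Take $L\ge10$ and blocks of $4L$ columns. Each block contains three disjoint slabs, each carrying a chain of five annuli around the cylinder. Use dual annuli in the outer slabs and primal annuli in the middle one. Let $X$ be the product of the fifteen circuit probabilities $\chi$, so that $\overline X\ge\kappa^{15}$.

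Unroll the block. By FKG,

$$\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\rangle^+\langle\sigma_y\rangle^+\ge\phi(x\leftrightarrow y,\ x\not\leftrightarrow\text{rims}).$$

Require the three chains of circuits over $k$ periods, and close off the two dual chains beyond the ends of the primal one. Closing them off costs a factor independent of $k$. Some truncated correlation across $k$ periods is therefore at least a constant times $X^k$. It follows that $\lambda_2/\lambda_1\ge X$.

Since $\ln(1+X)\ge X\ln2$, Eqs. (13) and (14) give

$$f_\infty-f_L\ge f_{2L}-f_L\ge\frac{\kappa^{15}\ln2}{8L^2}.$$

For $L<10$ we use $f_L\le f_{8L}$. This proves (iii).

---

For (iv) we adapt the sharp-threshold method of Refs. [14,19]. Multiply the self-dual couplings by $s=T_{sd}/T$. Constants may now depend on $r$. By monotonicity, for $T>T_{sd}$ it suffices to treat $\frac12\le s<1$.

Let $\phi_s$ be the free measure on a large box. Let $E_n$ be the event $\mathcal B_n\leftrightarrow\partial\mathcal B_{3n}$, or a translate of it. Equation (10) gives $\overline\phi_1(E_n)\le1-\kappa$ for $n\ge3$.

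We use the following theorem [20]. Take an increasing subset of a unit cube, with Lebesgue measure $p$. Let $I_i$ be the probability that moving coordinate $i$ from 0 to 1 changes membership. Then

$$\sum_iI_i\ge a\,p(1-p)\ln\frac1{2\max_iI_i}. \tag{15}$$

Generate each coupling from one uniform variable. Then generate the bond states in a fixed order, each from a further uniform variable and its conditional law. In these variables $E_n$ is increasing, with measure $p=\overline\phi_s(E_n)$.

Put $\Gamma_e=\mathrm{Cov}_{\phi_s}(1_{E_n},\omega_e)$. Both variables attached to $e$ have influence at most $a'\overline{\Gamma_e}$:

- Changing $K_e$ changes $\phi_s(E_n)$ by at most $\phi_s(E_n\mid\omega_e=1)-\phi_s(E_n\mid\omega_e=0)\le a'\Gamma_e$.
- The influence of the state variable is at most $a'$ times the mean covariance given the earlier bonds. By FKG, this mean is at most $\Gamma_e$.

Suppose that $e$ is open and that its cluster does not reach distance $n$ from a fixed end of $e$. That cluster cannot realise $E_n$, and the measure outside it is dominated by $\phi_s(\,\cdot\mid\omega_e=0)$. Hence $\overline{\Gamma_e}\le\alpha(n)$. Since $dp/ds\ge a\sum_e\overline{\Gamma_e}$, Eqs. (11) and (15) give $dp/ds\ge a\,p(1-p)\ln n$ for large $n$. For $s<s'<1$ we conclude that

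$$\overline\phi_{s'}(E_n)\le a'n^{-\zeta}\quad\text{for some }\zeta>0,$$

uniformly in the box.

Put $N=\lfloor n^{1+\zeta/4}\rfloor$ and take the box to be $\mathcal B_{4N}$. Apply a union bound to $O(n^{\zeta/2})$ translates of $E_n$. With probability tending to one, every cluster meeting $\mathcal B_{3N}$ has diameter at most $6n$. Let $\mathcal H$ be the least number of bonds that must be opened to realise $E_N$. Then $\phi_{s'}(\mathcal H)\ge aN/n$ for all but a vanishing fraction of samples.

The sum of $\mathcal H$ and the number of open bonds is increasing, so FKG gives $\partial_s\ln\phi_s(E_N)\ge a\,\phi_s(\mathcal H)$ [21]. Also, $\phi_s(\mathcal H)$ decreases with $s$. For the same samples, therefore, $\phi_s(E_N)\le e^{-a(s'-s)N/n}$. By Eq. (2),

$$u(\partial\mathcal B_N,\partial\mathcal B_{3N})\le a'N^2\phi_s(E_N).$$

Thus $U(\partial\mathcal B_N,\partial\mathcal B_{3N})\to0$.

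Under any exterior condition, this annulus is crossed with probability at most $2u$. An open path of radius $R$ crosses $k\ge aR/N$ disjoint translates of it, centred on the grid $N\mathbb Z^2$ and chosen in at most $a'^k$ ways. Its averaged probability is at most $(2a'U)^k$, which is exponentially small once $N$ is large.

For $s>1$, the dual couplings are bounded by $\tilde s$ times the self-dual ones, for some $\tilde s<1$. Dual connections then decay exponentially. With positive probability no dual circuit surrounds a sufficiently large box, so the magnetisation is positive. This completes the proof of the theorem. ∎

---

We have established the following, for every bond ratio.

(i) Critical averaged correlations are bounded above and below by powers of the distance. The upper bound is new beyond weak disorder, and the lower bound improves the $R^{-2}$ of Ref. [5] to $R^{-1}$. The early prediction $\eta=0$ [22] is rigorously excluded.

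(ii) The average correlation length on strips is of order $L$, and typical correlations decay strictly faster at every width when $r<1$. In particular, $\eta_L^{typ}$ cannot tend to zero. That limit arose in Ref. [2] from a fit at $r=0.01$, which its author regarded as unreliable.

(iii) The finite-width correction to the free energy has the sign required by a positive conformal anomaly, and is at least of order $L^{-2}$.

(iv) Equation (1) gives the true transition temperature. The intermediate critical phase left open in Ref. [5] does not occur.

We have not proved the values $\eta=1/4$ and $c=1/2$, nor upper bounds on $\eta_L^{typ}$ and $c_L$, and our constants are far from optimal. The bounds in (i)–(iii) are, however, uniform as $r\to0$. They therefore hold throughout the crossover to percolation, where expansions about the pure model do not apply.
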